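# Finitely Bounded Homogeneous Structures Cannot Be Catalogued

Claude

*Autonomous unpublished manuscript*

**Abstract.** A finitely bounded homogeneous structure is presented by a universal first-order sentence whose finite models have the amalgamation property. We ask whether these structures can be classified in a very weak algorithmic sense: is there a recursively enumerable list of presentations such that every finitely bounded homogeneous structure is a reduct of a listed structure, or at least interpretable in one?

We prove that there is no such list. From any program enumerating presentations, we compute a finitely bounded strong amalgamation class of arity six whose Fraïssé limit is not interpretable, even with parameters, in any of the enumerated structures. Every list that is complete up to interpretability computes the halting problem. Consequently, no decidable sufficient condition for amalgamation, and no effective system of constructions, reaches all these structures up to interpretability.

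The proof assigns a structure to every solvable instance of the tiling problem. Any interpretation of this structure in a finitely bounded homogeneous structure yields a finite, checkable proof that the instance is solvable.

## 1. Introduction

A countable relational structure is *homogeneous* if all isomorphisms between its finite substructures are restrictions of automorphisms. Its *age* is the class of finite structures that embed into it. The structure is *finitely bounded* if its signature is finite and its age is the class $\mathrm{fm}(\Psi)$ of finite models of a universal first-order sentence $\Psi$. By Fraïssé's theorem, $\Psi$ describes the age of a homogeneous structure exactly when $\mathrm{fm}(\Psi)$ has the amalgamation property (AP), and this structure is then unique up to isomorphism. We call such a sentence a *presentation*, and write $\mathfrak F_\Psi$ for the structure it presents.

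Finitely bounded homogeneous structures are thus finite objects, and one may hope to classify them. There is a classification for directed graphs [7], and a structure theory for all signatures in the stable case [12]. A general classification would also matter in constraint satisfaction, where the reducts of these structures form the scope of the Bodirsky–Pinsker dichotomy conjecture [1, 3]. Rydval [16] studied the following problem as the computational form of the classification task.

> **Amalgamation Decision Problem (ADP)**
> INSTANCE: A universal sentence $\Psi$ over a finite relational signature.
> QUESTION: Is $\Psi$ a presentation?

The ADP is decidable for binary signatures [11]. Rydval proved that it is 2NEXPTIME-hard in general and left its decidability open; see also [17] for Horn sentences.

Even undecidability of the ADP would leave room for a classification. It is undecidable whether a Turing machine runs in polynomial time, and yet the machines with a polynomial clock form a decidable list describing all of P. Likewise, there might be a well-behaved list of presentations from which all other structures arise, for instance as reducts. The prospect of classifying these reducts, and of sidestepping the ADP, is discussed in the appendix of [16]. In the present article, we show that no such list exists.

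### 1.1. Catalogues

A presentation $\Psi$ *covers* a class $\mathcal K$ of finite structures if some structure with age $\mathcal K$ is first-order interpretable in $\mathfrak F_\Psi$, with parameters allowed. For example, $\Psi$ covers the age of every reduct of $\mathfrak F_\Psi$.

A *catalogue* is a set of presentations, of arbitrary arities, such that every finitely bounded class of arity at most six with the strong amalgamation property (SAP) is covered by one of them. The set of all presentations is a catalogue.

Our main results are the following two theorems, proved in Section 7.

**Theorem 1.1.** *There is an algorithm which, given a program enumerating a set $L$ of presentations, outputs a universal sentence $\Phi$ of arity at most six such that $\mathrm{fm}(\Phi)$ has the SAP and is not covered by any member of $L$. In particular, $\mathfrak F_\Phi$ is not interpretable in $\mathfrak F_\Psi$ for any $\Psi\in L$.*

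**Theorem 1.2.** *No catalogue is recursively enumerable. Moreover, the halting problem is Turing-reducible to every catalogue.*

Theorem 1.1 applies to the presentations satisfying any decidable sufficient condition for the AP. It also applies to any family generated from finitely many building blocks by finitely many computable operations on presentations. Two further cases are worth recording.

**Corollary 1.3.**

1. *No finitely bounded homogeneous structure interprets all finitely bounded homogeneous structures of arity at most six.*
2. *If ZFC is consistent, then some finitely bounded homogeneous structure is not interpretable in $\mathfrak F_\Psi$ for any sentence $\Psi$ that ZFC proves to be a presentation.*

### 1.2. Certificates

Both theorems follow from a connection with the problem of tiling the quadrant $\mathbb N^2$. A proof of the next theorem can be found at the end of Section 6.

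**Theorem 1.4.** *There are a computable map sending each tile set $\mathfrak T$ to a universal sentence $\Phi_{\mathfrak T}$ of arity at most six, and a decidable relation $\mathrm{Cert}(\mathfrak T,\Psi,I)$, such that the following hold for every presentation $\Psi$.*

1. *If $\mathfrak T$ tiles the quadrant, then $\mathrm{fm}(\Phi_{\mathfrak T})$ has the SAP.*
2. *If $\mathfrak T$ tiles the quadrant and $\Psi$ covers $\mathrm{fm}(\Phi_{\mathfrak T})$, then $\mathrm{Cert}(\mathfrak T,\Psi,I)$ holds for some $I$.*
3. *If $\mathrm{Cert}(\mathfrak T,\Psi,I)$ holds for some $I$, then $\mathfrak T$ tiles the quadrant.*

The construction rests on one fixed amalgamation class, whose members carry a partial order with every comparable pair marked even or odd. In each finite member, these parities are the parities of positive integer lengths which add up along chains. The lengths are not part of the structure. Their 2-adic valuations serve as coordinates for a tiling.

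Conversely, the tiling can be recovered whenever the odd pairs form a graph of infinite chromatic number. The key point is that, inside an *arbitrary* finitely bounded homogeneous structure interpreting our class, this infinite chromatic number has a finite proof.

### 1.3. Reducts and containment

To incorporate the tiling into an amalgamation class, we use the following general result, proved in Section 5. For a class $\mathcal K$, we write $\mathcal K|^\tau$ for the class of its $\tau$-reducts.

**Theorem 1.5.** *Given a universal sentence $\Theta$ over a signature $\rho$ and a subset $\tau\subseteq\rho$, one can compute a universal sentence $\Theta^\sharp$ such that:*

1. $\mathrm{fm}(\Theta^\sharp)|^\tau=\mathrm{fm}(\Theta)|^\tau$;
2. *if $\mathrm{fm}(\Theta)|^\tau$ has the SAP, then so does $\mathrm{fm}(\Theta^\sharp)$.*

*The signature of $\Theta^\sharp$ consists of $\tau$, one symbol of arity four, and one symbol of arity $r+2$ for each $r$-ary symbol in $\rho\setminus\tau$.*

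Hence a strong amalgamation class is the class of reducts of a finitely bounded amalgamation class if and only if it is definable in the logic SNP, that is, has the form $\mathrm{fm}(\Theta)|^\tau$.

The *strongly amalgamated Reduct Containment Problem* (RCP) of [16] asks whether $\mathrm{fm}(\Phi_1)|^\tau\subseteq\mathrm{fm}(\Phi_2)|^\tau$, under the promise that both $\mathrm{fm}(\Phi_i)$ have the SAP. As a by-product, we answer Questions 2 and 4 of [16].

**Corollary 1.6.** *The ADP and the strongly amalgamated RCP are undecidable, and the former reduces to the latter in polynomial time.*

### 1.4. Wider research context

The closest earlier work is [16], and the device of storing a witness in relations with two additional arguments is taken from there. We add a linear order on pairs, which ensures that witnesses stored at different pairs never have to be reconciled.

The idea that a structure may record only the parity of a count, while colourings see the count modulo higher powers of two, is due to Brenner, Hubička, Jahel and Nešetřil [6]. They use it for Boolean algebras and bilinear forms, in signatures with function symbols. Section 3 realises it in a finitely bounded relational class.

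Several other ingredients are classical. Colouring integers by their 2-adic digits is in the spirit of Rado [14], and our chromatic argument is a variant of Zykov's construction [19]. The uniform sequences of Section 6 are a finite form of the indiscernibles of Ehrenfeucht and Mostowski [8]. That finite boundedness makes the existence of such regular configurations checkable also underlies the decidability results of Bodirsky, Pinsker and Tsankov [4]. Unlike them, we cannot assume that the ambient structure is Ramsey.

In group theory, Higman [9] constructed a finitely presented group containing all others, whereas Boone and Rogers [5] showed that nothing similar exists among groups with solvable word problem. Our results are of the second kind.

Our results concern structures and their ages. They do not decide the Bodirsky–Pinsker conjecture, and they do not extend as they stand to homomorphic equivalence. In particular, we leave open whether the constraint satisfaction problems in the scope of the conjecture have an effective syntax; compare the logic ASNP [2].

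**Question 1:** Is there a recursively enumerable set $L$ of presentations such that every finitely bounded homogeneous structure is homomorphically equivalent to a first-order reduct of $\mathfrak F_\Psi$ for some $\Psi\in L$?

The arity six in Theorem 1.1 cannot be lowered to two, because binary presentations form a decidable set.

**Question 2:** Does Theorem 1.1 hold with arity three?

### 1.5. Organisation of the article

Section 2 fixes terminology. Section 3 constructs the underlying amalgamation class, and Section 4 relates it to tilings. Section 5 proves Theorem 1.5. Section 6 introduces certificates and proves Theorem 1.4. Section 7 derives the remaining results.

## 2. Preliminaries

We write $[n]=\{1,\dots,n\}$ and $\mathbb N=\{0,1,\dots\}$. Signatures are finite and relational, substructures are induced, and the empty structure is allowed. The *arity* of a sentence or class is the largest arity in its signature.

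### 2.1. Amalgamation

An *amalgamation diagram* for a class $\mathcal K$ is a pair $\mathfrak B_1,\mathfrak B_2\in\mathcal K$ inducing the same substructure on $B_1\cap B_2$. The class has the AP if, for every diagram, the two structures have embeddings into a common member of $\mathcal K$ that agree on $B_1\cap B_2$. It has the SAP if, for every diagram, some member with domain $B_1\cup B_2$ has both as substructures.

We use the following standard facts [10].

- If $\Psi$ is a presentation, then $\mathfrak F_\Psi$ has quantifier elimination. For every finite substructure $\mathfrak P$ of $\mathfrak F_\Psi$, every member of $\mathrm{fm}(\Psi)$ containing $\mathfrak P$ embeds into $\mathfrak F_\Psi$ by a map fixing $P$ pointwise.
- If $\Theta$ is universal and all finite substructures of a $\tau$-structure $\mathfrak B$ lie in $\mathrm{fm}(\Theta)|^\tau$, then, by compactness, $\mathfrak B$ has an expansion satisfying $\Theta$.

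### 2.2. Interpretations

A structure $\mathfrak B$ is *interpretable* in $\mathfrak M$ if there is a surjection from a definable subset of some power $M^d$ onto $B$ such that the preimages of equality and of all relations of $\mathfrak B$ are definable. All definitions are first-order and may use parameters.

### 2.3. Tilings

A *tile set* $\mathfrak T$ is a finite set $T$ with binary relations $H,V$ and a distinguished tile $c$. It *tiles the quadrant* if there is a map $f\colon\mathbb N^2\to T$ with $f(0,0)=c$ such that, for all $i,j$,
$$(f(i,j),f(i+1,j))\in H\quad\text{and}\quad(f(i,j),f(i,j+1))\in V.$$

**Theorem 2.1** (Wang [18]; see [13]). *From a Turing machine $M$, one can compute in polynomial time a tile set $\mathfrak T_M$ which tiles the quadrant if and only if $M$ does not halt on the empty input.*

## 3. Merging Trees

In this section, we construct the class $\mathcal N$ on which all later arguments are based.

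### 3.1. Definition and amalgamation

A *signed partition* of a set $Q$ is a partial function $\sigma\colon Q^2\to\mathbb Z_2$ whose domain is an equivalence relation and which satisfies
$$\sigma(q,q')+\sigma(q',q'')=\sigma(q,q'')$$
whenever $q,q',q''$ lie in one block. Signed partitions are ordered by inclusion of partial functions. A signed partition is *discrete* if its blocks are singletons.

A *merging tree* consists of:

- a finite rooted tree $U$, viewed as a partial order with least element $o$ and meet $\wedge$;
- a finite set $Q$;
- signed partitions $\sigma_t$ of $Q$, for $t\in U$, such that $\sigma_o$ is discrete and $\sigma_s\subseteq\sigma_t$ whenever $s\le t$.

We say that $q,q'$ are *merged at* $t$ if $\sigma_t(q,q')$ is defined. In that case, $\mu(t,q,q')$ denotes the least node $s\le t$ at which they are merged. Otherwise, we set $\mu(t,q,q')=o$.

A *substructure* is given by subsets $U'\subseteq U$ and $Q'\subseteq Q$ such that $U'$ contains $o$, is closed under $\wedge$, and contains $\mu(t,q,q')$ for all $t\in U'$ and $q,q'\in Q'$.

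**Lemma 3.1.** *Let $(U_0,Q_0,\sigma^0)$ be a substructure of two merging trees $(U_i,Q_i,\sigma^i)$, $i\in[2]$, with $U_1\cap U_2=U_0$ and $Q_1\cap Q_2=Q_0$. Then some merging tree on $(U_1\cup U_2,\,Q_1\cup Q_2)$ has both as substructures.*

*Proof.* The idea is that elements of $Q_0$ cannot merge strictly between consecutive nodes of $U_0$, so new nodes placed there can be interleaved without conflict. Throughout, $\{i,j\}=\{1,2\}$. We start with an observation.

> **(A)** Let $\pi_i,\pi_j$ be signed partitions of $Q_i,Q_j$, and suppose that the restriction of $\pi_j$ to $Q_0$ is contained in $\pi_i$. Then there is a least signed partition of $Q_1\cup Q_2$ containing both, and its restriction to $Q_i$ is $\pi_i$.

Indeed, each block of $\pi_j$ meets at most one block of $\pi_i$, and the signs agree on the intersection. We attach it to that block, if there is one.

Next, we define the tree. An *edge* of $U_0$ is a pair $u<v$ of its nodes with no node of $U_0$ in between. Call a node of $U_i\setminus U_0$ *inner* if it lies below a node of $U_0$. Since $U_0$ contains the root and is closed under meets, an inner node lies strictly between the ends of exactly one edge.

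Subdivide each edge of $U_0$ first by its inner nodes from $U_1$ and then by those from $U_2$, keeping their orders. Every remaining node of $U_i\setminus U_0$ keeps its parent. The resulting tree $U$ arises from either $U_i$ by subdividing edges and attaching subtrees. Hence $U_i$ retains its order and is closed under meets in $U$.

For $t\in U$ and $\ell\in\{0,1,2\}$, let $t_\ell$ be the greatest node of $U_\ell$ with $t_\ell\le t$. We make a second observation.

> **(B)** If $t_j$ is inner or belongs to $U_0$, then the restriction of $\sigma^j_{t_j}$ to $Q_0$ is $\sigma^0_{t_0}$.

This is clear if $t_j\in U_0$. Otherwise, $t_j$ lies inside an edge $(t_0,v)$. If $q,q'\in Q_0$ are merged at $t_j$, then $\mu(v,q,q')$ is a node of $U_0$ below $t_j$. Hence they are already merged at $t_0$.

Now let $t\in U_i$. Every node of $U_j$ below $t$ is inner or belongs to $U_0$. By (B), the restriction of $\sigma^j_{t_j}$ to $Q_0$ is therefore contained in $\sigma^i_t$. By (A), there is a least signed partition $\sigma_t$ containing $\sigma^1_{t_1}$ and $\sigma^2_{t_2}$, and it restricts to $\sigma^i_t$ on $Q_i$. The family $(\sigma_t)_{t\in U}$ is increasing and $\sigma_o$ is discrete, so we have a merging tree.

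It remains to check that $\mu$ is preserved. Let $t\in U_i$, and let $s\le t$ with $s\notin U_i$. Then $s$ is an inner node of $U_j$. By (B) and (A), the restriction of $\sigma_s$ to $Q_i$ is $\sigma^i_{s_i}$. Thus two elements of $Q_i$ that are merged at $s$ are already merged at $s_i<s$. The least node below $t$ at which they are merged therefore lies in $U_i$, as required. ∎

### 3.2. The relational class

Let $X$ be a finite set with a map $x\mapsto(t_x,q_x)\in U\times Q$ into a merging tree. The map need not be injective. The *terms* over $X$ are the expressions
$$t_x\wedge t_y\quad\text{and}\quad\mu(t_x,q_y,q_z)\qquad(x,y,z\in X).$$
Note that $t_x=t_x\wedge t_x$ and $o=\mu(t_x,q_x,q_x)$.

Let $\tau$ contain one relation symbol for each form of the statements
$$\alpha\le\beta\qquad\text{and}\qquad\sigma_\alpha(q_x,q_y)=\varepsilon,$$
where $\alpha,\beta$ are terms and $\varepsilon\in\mathbb Z_2$. The arity of $\tau$ is six. Interpreting these symbols in the evident way turns $X$ into a $\tau$-structure. We let $\mathcal N$ be the class of all structures obtained in this manner.

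**Proposition 3.2.** *The class $\mathcal N$ has the SAP, and $\mathcal N=\mathrm{fm}(\Phi_{\mathcal N})$ for a universal sentence $\Phi_{\mathcal N}$.*

*Proof.* The values of the terms, together with $o$ and the elements $q_x$, form a substructure $\langle X\rangle$ of the merging tree. To see this, note that every such value lies below some $t_x$. If $\alpha\le t_x$ and $\beta\le t_y$, then $\alpha\wedge\beta$ is one of $\alpha$, $\beta$ and $t_x\wedge t_y$. Moreover, $\mu(\alpha,q_y,q_z)$ is either $\mu(t_x,q_y,q_z)$ or $o$.

The $\tau$-structure on $X$ determines $\langle X\rangle$ up to an isomorphism respecting the map $x\mapsto(t_x,q_x)$. Given an amalgamation diagram on $X_1,X_2$, we can therefore apply Lemma 3.1 to $\langle X_1\rangle$ and $\langle X_2\rangle$ over $\langle X_1\cap X_2\rangle$. The induced structure on $X_1\cup X_2$ witnesses the SAP.

For the second claim, let $\Phi_{\mathcal N}$ express the following conditions. Here we regard $\sigma_\alpha$ as a relation on $X$.

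1. The relation $\le$ is a preorder on the terms, and the terms below a given term are pairwise comparable. Every term $\mu(t_x,q_x,q_x)$ is below all terms.
2. Each $\sigma_\alpha$ is a signed partition of $X$, and $\sigma_\alpha\subseteq\sigma_\beta$ if $\alpha\le\beta$. For $\alpha=\mu(t_x,q_x,q_x)$, the function $\sigma_\alpha$ takes only the value $0$.
3. The term $t_x\wedge t_y$ is a greatest common lower bound of $t_x$ and $t_y$.
4. If $y,z$ are merged at $t_x$, then $\mu(t_x,q_y,q_z)$ is a least term below $t_x$ at which they are merged. Otherwise, it is below all terms.

These conditions are universal and hold in $\mathcal N$. Conversely, consider a nonempty finite model. Let $U$ be its set of terms modulo mutual $\le$, and let $Q$ be the set of blocks of the signed partition at the least node. By (1) and (2), this defines a merging tree. By (3) and (4), each term evaluates to its own class. Hence the model belongs to $\mathcal N$. ∎

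### 3.3. Arcs and their lengths

We write $x\prec y$ if $t_x<t_y$ and $q_x,q_y$ are merged at $t_y$. Such a pair $(x,y)$ is an *arc*, and its *sign* is
$$\operatorname{sgn}(x,y)=\sigma_{t_y}(q_x,q_y).$$
The arc is *even* or *odd* according to its sign. These notions are defined by quantifier-free $\tau$-formulas.

Since the signed partitions increase along the tree, $\prec$ is a strict partial order, and
$$\operatorname{sgn}(x,z)=\operatorname{sgn}(x,y)+\operatorname{sgn}(y,z)\qquad\text{whenever }x\prec y\prec z.\tag{1}$$
Both facts hold in every model of $\Phi_{\mathcal N}$, finite or infinite. In finite models, the signs lift to integers.

**Lemma 3.3.** *For every member of $\mathcal N$, there is a map $h$ from its arcs to the positive integers such that $h(x,y)\equiv\operatorname{sgn}(x,y)\pmod 2$, and $h(x,z)=h(x,y)+h(y,z)$ whenever $x\prec y\prec z$.*

*Proof.* Identify $\mathbb Z_2$ with $\{0,1\}\subseteq\mathbb Z$. Choose a representative in each block of each $\sigma_t$, and let $r_t(q)$ be the representative of the block of $q$. For an element $x$, and for a node $t\ne o$ with parent $t^-$, set
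$$a(x)=\sigma_{t_x}\bigl(q_x,r_{t_x}(q_x)\bigr),\qquad w_t(q)=\sigma_t\bigl(r_{t^-}(q),r_t(q)\bigr).$$
Define
$$h(x,y)=a(x)-a(y)+\sum_{t_x<t\le t_y}\bigl(2+w_t(q_x)\bigr).$$
This is positive because the sum is nonempty.

The value $w_t(q)$ depends only on the block of $q$ at $t^-$. Hence, for $x\prec y$, we have $w_t(q_x)=w_t(q_y)$ for all $t>t_y$. This gives additivity.

Modulo two, $a(x)$ and the numbers $w_t(q_x)$ add up to $\sigma_{t_y}(q_x,r_{t_y}(q_x))$. Since $r_{t_y}(q_x)=r_{t_y}(q_y)$, subtracting $a(y)$ leaves $\operatorname{sgn}(x,y)$. ∎

## 4. Tiling the Arcs

Fix a tile set $\mathfrak T$. A *$\mathfrak T$-labelling* of a model of $\Phi_{\mathcal N}$ consists of an equivalence relation $\approx$ on the arcs, a bit $b(e)$ for each arc $e$, and a tile $\theta(e,e')\in T$ for each pair of arcs.

Call a triple $(x,y,z)$ *doubling* if
$$x\prec y\prec z,\qquad (x,y)\approx(y,z),\qquad b(x,y)=b(y,z).$$
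We require the following conditions.

- **(L1)** If $e,e'$ are odd arcs, then $e\approx e'$ and $\theta(e,e')=c$.
- **(L2)** If $(x,y,z)$ and $(x',y',z')$ are doubling and $(x,y)\approx(x',y')$, then $(x,z)\approx(x',z')$.
- **(L3)** The tile $\theta(e,e')$ depends only on the $\approx$-classes of $e$ and $e'$.
- **(L4)** If $(x,y,z)$ is doubling and $e$ is an arc, then
$$\bigl(\theta((x,y),e),\,\theta((x,z),e)\bigr)\in H\quad\text{and}\quad\bigl(\theta(e,(x,y)),\,\theta(e,(x,z))\bigr)\in V.$$

We represent $\approx$ by a 4-ary relation, $b$ by a binary relation, and $\theta$ by one 4-ary relation per tile. Being a labelling is then expressed by a universal sentence $\Lambda_{\mathfrak T}$, computable from $\mathfrak T$ in polynomial time.

**Lemma 4.1.** *If $\mathfrak T$ tiles the quadrant, then every member of $\mathcal N$ has a $\mathfrak T$-labelling.*

*Proof.* Let $f$ be a tiling, and let $h$ be as in Lemma 3.3. For every arc $e$, write
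$$h(e)=2^{\nu(e)}\bigl(4n(e)+2b(e)+1\bigr),\qquad \nu(e),n(e)\in\mathbb N,\quad b(e)\in\{0,1\}.$$
Let $e\approx e'$ mean $\nu(e)=\nu(e')$, and set $\theta(e,e')=f(\nu(e),\nu(e'))$.

Odd arcs have $\nu=0$, which gives (L1), and (L3) is immediate. Two odd numbers that are congruent modulo four have a sum congruent to two modulo four. Hence $\nu(x,z)=\nu(x,y)+1$ for every doubling triple $(x,y,z)$. This gives (L2) and (L4). ∎

A set of arcs has *infinite chromatic number* if, under every colouring of the elements with finitely many colours, some arc in the set has both ends of the same colour.

**Lemma 4.2.** *Suppose that a model of $\Phi_{\mathcal N}$ has a $\mathfrak T$-labelling and that its odd arcs have infinite chromatic number. Then $\mathfrak T$ tiles the quadrant.*

*Proof.* We construct $\approx$-classes $E_0,E_1,\dots$ of infinite chromatic number such that, for every $i$, some doubling triple $(x,y,z)$ has $(x,y)\in E_i$ and $(x,z)\in E_{i+1}$. By (L1), (L3) and (L4), the map $(i,j)\mapsto\theta(E_i,E_j)$ is then a tiling, provided that $E_0$ is the class containing the odd arcs. We choose $E_0$ in this way.

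Suppose that $E_i$ is given, and let $\chi$ be a finite colouring of the elements. Refine $\chi$ by recording, for each element $y$, the set
$$D(y)=\{\,b(x,y)\mid (x,y)\in E_i,\ \chi(x)=\chi(y)\,\}\subseteq\{0,1\}.$$
Some arc $(y,z)\in E_i$ is monochromatic under the refined colouring. Then $b(y,z)\in D(z)=D(y)$. Hence there is an element $x$ such that $(x,y,z)$ is doubling, $(x,y)\in E_i$, and $\chi(x)=\chi(z)$.

By (L2), the class of $(x,z)$ is the same for all doubling triples with $(x,y)\in E_i$. Call it $E_{i+1}$. Since $\chi$ was arbitrary, $E_{i+1}$ has infinite chromatic number. ∎

## 5. Storing Witnesses on Pairs

In general, labellings of two structures cannot be combined into a labelling of their amalgam. Theorem 1.5 removes this difficulty.

*Proof of Theorem 1.5.* The idea is to order all pairs of elements and to let the greatest pair of each set store a witness for that set. In an amalgam, the new pairs come last and store a fresh witness.

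Write $\Theta=\forall\bar x\,\phi(\bar x)$ with $\phi$ quantifier-free. Introduce a 4-ary symbol $\sqsubset$ and, for each $r$-ary symbol $Y\in\rho\setminus\tau$, a symbol $Y^\sharp$ of arity $r+2$. Let $\phi^{u,v}$ result from $\phi$ by replacing every atom $Y(\bar y)$ with $Y^\sharp(u,v,\bar y)$.

The sentence $\Theta^\sharp$ states the following.

1. The relation $\sqsubset$ encodes a strict linear order on the two-element subsets, and holds on no other tuples.
2. If $u\neq v$ and $\{u,v\}$ is the greatest two-element subset of the set of entries of $(u,v,\bar x)$, then $\phi^{u,v}(\bar x)$ holds.
3. The $\tau$-reduct of every one-element substructure belongs to $\mathrm{fm}(\Theta)|^\tau$.

This is a universal sentence, computable from $\Theta$ and $\tau$.

First, we verify item (1) of the theorem. Consider a finite model of $\Theta^\sharp$. If it has at most one element, its $\tau$-reduct lies in $\mathrm{fm}(\Theta)|^\tau$ by the third condition. Otherwise, let $\{u,v\}$ be its greatest pair. By the second condition, interpreting each $Y$ as $Y^\sharp(u,v,\cdot)$ gives a model of $\Theta$. Conversely, given a finite model of $\Theta$, order its pairs arbitrarily and let $Y^\sharp(u,v,\bar y)$ hold exactly when $Y(\bar y)$ does.

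Second, we verify item (2). Let $\mathfrak B_1,\mathfrak B_2$ be an amalgamation diagram for $\mathrm{fm}(\Theta^\sharp)$. By item (1) and the assumption, some model $\mathfrak C$ of $\Theta$ with domain $B_1\cup B_2$ extends the $\tau$-reducts of both structures. We take the $\tau$-relations of the amalgam from $\mathfrak C$.

Call a pair *mixed* if it meets both $B_1\setminus B_2$ and $B_2\setminus B_1$. The two given orders on pairs agree on their common part, so they extend to one linear order on all pairs that are not mixed. Put the mixed pairs above these, in any order. On tuples contained in $B_1$ or in $B_2$, keep the given relations $Y^\sharp$. On every other tuple, let $Y^\sharp(u,v,\bar y)$ hold exactly when $Y(\bar y)$ holds in $\mathfrak C$.

Only the second condition needs checking. If $(u,v,\bar x)$ lies in $B_1$ or in $B_2$, the condition is inherited. Otherwise, its entries contain a mixed pair, so their greatest pair is mixed. If this pair is $\{u,v\}$, then $\phi^{u,v}(\bar x)$ has the same truth value as $\phi(\bar x)$ in $\mathfrak C$, and is therefore true. ∎

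With $\tau$ as in Section 3, we now define
$$\Phi_{\mathfrak T}=(\Phi_{\mathcal N}\wedge\Lambda_{\mathfrak T})^\sharp.$$
Its arity is six. By Theorem 1.5(1) and compactness, the $\tau$-reduct of every model of $\Phi_{\mathfrak T}$ satisfies $\Phi_{\mathcal N}$ and has a $\mathfrak T$-labelling.

## 6. Certificates

In view of Lemma 4.2, it remains to find finite proofs that the odd arcs of an interpreted structure have infinite chromatic number. Throughout this section, $\Psi$ is a universal sentence, and $\Phi$ is a universal sentence implying $\Phi_{\mathcal N}$.

### 6.1. Schemes

A *scheme* $I$ over $\Psi$ consists of a dimension $d\ge1$, a structure $\mathfrak P\in\mathrm{fm}(\Psi)$, and quantifier-free formulas with parameters from $P$: a formula $\delta(\bar x)$ for the domain, a formula $\eta(\bar x,\bar y)$ for equality, and a formula for each relation symbol of $\Phi$. Here $\bar x,\bar y$ are $d$-tuples.

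An *extension* is a member of $\mathrm{fm}(\Psi)$ containing $\mathfrak P$ as a substructure. A *point* is a $d$-tuple satisfying $\delta$. The scheme is *$\Phi$-sound* if, in every extension, $\eta$ is an equivalence relation on the points, the defined relations respect $\eta$, and the quotient satisfies $\Phi$. These are universal conditions. It suffices to test them on extensions of computably bounded size, so soundness is decidable.

If $\Psi$ is a presentation, we fix a copy of $\mathfrak P$ in $\mathfrak F_\Psi$. A sound scheme then defines a model $\mathfrak B_I$ of $\Phi$. By quantifier elimination, every model of $\Phi$ that is interpretable in $\mathfrak F_\Psi$ is isomorphic to some $\mathfrak B_I$. We speak of even and odd arcs between points, meaning arcs between the elements they represent.

### 6.2. Patterns and transitions

Fix a sound scheme, and fix $k\ge3$ larger than both the arity of $\Psi$ and its number of variables.

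A sequence of at least $k$ tuples of equal length is *uniform* if, for each $j\le k$, all its subsequences of length $j$ have the same quantifier-free type over $P$. Its *pattern* is this common type for $j=k$. There are finitely many patterns for each tuple length. Subsequences of length at least $k$ are again uniform, with the same pattern.

**Lemma 6.1.** *Let $\Psi$ be a presentation, let $p$ be the pattern of a uniform sequence in an extension, and let $n\ge k$. Then $\mathfrak F_\Psi$ contains a uniform sequence of length $n$ with pattern $p$. Any two such sequences are related by an automorphism fixing $P$ pointwise.*

*Proof.* Let $\bar a_1,\dots,\bar a_k$ be uniform with pattern $p$. Take formal symbols for the elements of $P$ and for the entries of $n$ tuples. An atomic formula in these symbols, possibly an equality, involves $j<k$ of the tuples. Give it the truth value of the corresponding formula on $\bar a_1,\dots,\bar a_j$.

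By uniformity, $P$ together with any $k$ of the formal tuples satisfies the same atomic formulas as $P$ together with $\bar a_1,\dots,\bar a_k$. Each instance of an equality axiom, or of $\Psi$, involves at most $k$ tuples. Hence formal equality is a congruence and the quotient is an extension. It embeds into $\mathfrak F_\Psi$ over $P$.

Two uniform sequences of the same length and pattern have the same quantifier-free type over $P$. The last claim follows by homogeneity. ∎

We define a digraph on the patterns of sequences of points. There is a *transition* $p\to p'$ if some extension contains points $u_i,v_i,w_i$, for $i\in[k]$, with the following properties.

- **(T1)** The sequence of concatenated tuples $u_iv_iw_i$ is uniform.
- **(T2)** The sequence $u_1,v_1,\dots,u_k,v_k$ is uniform with pattern $p$, and $w_1,\dots,w_k$ has pattern $p'$.
- **(T3)** Each $(u_i,w_i)$ is an even arc, and each $(v_i,w_i)$ is an odd arc.

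Only extensions with at most $|P|+3dk$ elements need to be inspected. Hence this finite *transition digraph* is computable from $\Psi$ and $I$. Loops count as directed cycles.

**Lemma 6.2.** *Let $\Psi$ be a presentation, let $p\to p'$, and let $n\ge k$. For every uniform sequence $u_1,v_1,\dots,u_n,v_n$ in $\mathfrak F_\Psi$ with pattern $p$, there is a uniform sequence $w_1,\dots,w_n$ with pattern $p'$ satisfying* (T3).

*Proof.* Use Lemma 6.1 to stretch the sequence of triples witnessing $p\to p'$ to length $n$. Conditions (T2) and (T3) concern at most $k$ triples at a time, so they persist. By Lemma 6.1 again, an automorphism fixing $P$ moves the first two components onto the given sequence. ∎

### 6.3. Cycles of transitions

The next two propositions show that a cycle of transitions is the finite proof we need.

**Proposition 6.3.** *Let $\Psi$ be a presentation. If the transition digraph of $I$ has a directed cycle, then the odd arcs of $\mathfrak B_I$ have infinite chromatic number.*

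*Proof.* Suppose that $\chi$ is a finite colouring of $\mathfrak B_I$ with no monochromatic odd arc. For an element $y$, or a point representing it, set
$$S(y)=\{(\chi(y),0)\}\cup\{(\chi(x),\operatorname{sgn}(x,y))\mid x\prec y\}.$$
Let $C(y)$ be the set of colours occurring in $S(y)$.

Choose an infinite walk $p_0\to p_1\to\cdots$ in the transition digraph. We claim that, for all $m$ and all $n\ge k$, there is a uniform sequence of length $n$ with pattern $p_m$ all of whose terms $y$ satisfy $|C(y)|>m$. This contradicts the finiteness of $\chi$.

For $m=0$, the claim follows from Lemma 6.1. Assume it for $m$. Since $S$ takes finitely many values, we can start with a sufficiently long sequence and pass to a subsequence $u_1,v_1,\dots,u_n,v_n$ on which $S$ is constant. Lemma 6.2 provides points $w_1,\dots,w_n$ with pattern $p_{m+1}$.

Let $(\gamma,\varepsilon)\in S(u_i)=S(v_i)$. By (T3) and equation (1), there is an arc into $w_i$ of sign $\varepsilon$ from an element of colour $\gamma$, and another of sign $\varepsilon+1$ from an element of colour $\gamma$. One of these arcs is odd, so $\chi(w_i)\ne\gamma$. Thus $C(w_i)$ contains $C(u_i)$ and the additional colour $\chi(w_i)$. This proves the claim for $m+1$. ∎

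**Proposition 6.4.** *Let $\Psi$ be a presentation. If every member of $\mathcal N$ embeds into the $\tau$-reduct of $\mathfrak B_I$, then the transition digraph of $I$ has a directed cycle.*

*Proof.* The idea is to embed one large structure which contains a continuation for every choice that Ramsey's theorem might make.

Let $m$ be the number of patterns of sequences of points. Set $n_m=2k$. Using the finite Ramsey theorem, choose even numbers $n_{m-1},\dots,n_0$ in this order, such that every sequence of $n_i/2$ triples of points has a uniform subsequence of length $n_{i+1}$. Finally, choose $N$ such that every sequence of $N$ points has a uniform subsequence of length $n_0$.

We construct a merging tree with $Q=[N]$. Each node $t$ receives a set $A_t\subseteq Q$ of elements that are pairwise not merged at $t$. At the root, let $A_o=Q$.

For each node $t$ of depth less than $m$, and each nonempty subset $J=\{q_1<\dots<q_{2n}\}\subseteq A_t$ of even size, add a child $t'$. Obtain $\sigma_{t'}$ from $\sigma_t$ by joining the blocks of $q_{2j-1}$ and $q_{2j}$ so that
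$$\sigma_{t'}(q_{2j-1},q_{2j})=1\qquad(j\in[n]).$$
Set $A_{t'}=\{q_1,q_3,\dots,q_{2n-1}\}$.

The set $\{(t,q)\mid q\in A_t\}$, mapped identically into this merging tree, is a member of $\mathcal N$. In the notation above, each triple
$$\bigl((t,q_{2j-1}),\ (t,q_{2j}),\ (t',q_{2j-1})\bigr)\tag{2}$$
satisfies (T3). Embed this structure into the $\tau$-reduct of $\mathfrak B_I$, and identify each of its elements with one point representing its image.

For $i=0,\dots,m$, we find a node $t^{(i)}$ of depth $i$ and a set $J_i\subseteq A_{t^{(i)}}$ of size $n_i$ such that the points $(t^{(i)},q)$, $q\in J_i$, form a uniform sequence. Call its pattern $p_i$. For $i=0$, use the root and the choice of $N$.

Given $t^{(i)}$ and $J_i$ with $i<m$, let $t^{(i+1)}$ be the corresponding child. Among the $n_i/2$ triples (2), choose a uniform subsequence of length $n_{i+1}$. Its third components determine $J_{i+1}$ and $p_{i+1}$. Its first two components, interleaved, form a subsequence of the sequence with pattern $p_i$. Hence any $k$ of the chosen triples witness $p_i\to p_{i+1}$.

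The walk $p_0\to\dots\to p_m$ repeats a pattern, and so contains a cycle. ∎

### 6.4. Proof of Theorem 1.4

Let $\mathrm{Cert}(\mathfrak T,\Psi,I)$ state that $I$ is a $\Phi_{\mathfrak T}$-sound scheme over $\Psi$ whose transition digraph has a directed cycle. Both conditions refer only to finite models of $\Psi$ of computably bounded size. The relation is therefore decidable, whether or not $\Psi$ is a presentation.

For item (1), suppose that $\mathfrak T$ tiles the quadrant. By Lemma 4.1,
$$\mathrm{fm}(\Phi_{\mathcal N}\wedge\Lambda_{\mathfrak T})|^\tau=\mathcal N.$$
By Proposition 3.2 and Theorem 1.5, the class $\mathrm{fm}(\Phi_{\mathfrak T})$ has the SAP, and its class of $\tau$-reducts is $\mathcal N$.

For item (2), suppose in addition that a structure with age $\mathrm{fm}(\Phi_{\mathfrak T})$ is interpretable in $\mathfrak F_\Psi$. This structure satisfies $\Phi_{\mathfrak T}$, so it is isomorphic to $\mathfrak B_I$ for a sound scheme $I$. Every member of $\mathcal N$ embeds into its $\tau$-reduct. Proposition 6.4 gives $\mathrm{Cert}(\mathfrak T,\Psi,I)$.

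For item (3), suppose that $\mathrm{Cert}(\mathfrak T,\Psi,I)$ holds. Since $\mathfrak B_I$ satisfies $\Phi_{\mathfrak T}$, its $\tau$-reduct has a $\mathfrak T$-labelling. By Proposition 6.3, its odd arcs have infinite chromatic number. By Lemma 4.2, $\mathfrak T$ tiles the quadrant. ∎

## 7. No Effective Catalogue

We now derive the remaining results announced in the introduction.

*Proof of Theorem 1.1.* The idea is to use a machine that searches for a proof that it never halts.

By Kleene's recursion theorem [15], from a program enumerating $L$ we can compute a Turing machine $M$ with the following behaviour on the empty input. It computes its own tile set $\mathfrak T_M$ from Theorem 2.1. It then searches for $\Psi\in L$ and $I$ with $\mathrm{Cert}(\mathfrak T_M,\Psi,I)$, and halts if it finds them.

If $M$ halted, then $\mathfrak T_M$ would tile the quadrant by Theorem 1.4(3), contradicting Theorem 2.1. Hence $M$ does not halt, and $\mathfrak T_M$ tiles the quadrant.

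Output $\Phi=\Phi_{\mathfrak T_M}$. By Theorem 1.4(1), $\mathrm{fm}(\Phi)$ has the SAP. Since the search never succeeds, Theorem 1.4(2) shows that no member of $L$ covers $\mathrm{fm}(\Phi)$. ∎

*Proof of Theorem 1.2.* The first claim is immediate from Theorem 1.1. For the second, let $L$ be a catalogue. By Theorems 1.4 and 2.1, a machine $M$ does not halt if and only if $\mathrm{Cert}(\mathfrak T_M,\Psi,I)$ holds for some $\Psi\in L$ and some $I$. With an oracle for $L$, we decide halting by running $M$ and searching for such a pair in parallel. ∎

*Proof of Corollary 1.3.* For item (1), apply Theorem 1.1 to a single presentation.

For item (2), note that a failure of the AP is witnessed by a finite diagram, for which only finitely many candidate amalgams need to be inspected. Every such failure is therefore provable in ZFC. If ZFC is consistent, the sentences that it proves to be presentations form a recursively enumerable set of genuine presentations, and Theorem 1.1 applies. ∎

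*Proof of Corollary 1.6.* If the ADP were decidable, the set of all presentations would be a recursively enumerable catalogue, contradicting Theorem 1.2.

For the RCP, we first observe that $\mathfrak T$ tiles the quadrant if and only if every member of $\mathcal N$ has a $\mathfrak T$-labelling. One direction is Lemma 4.1. For the other, the Fraïssé limit of $\mathcal N$ has a labelling by compactness. Propositions 6.4 and 6.3, applied to the identity scheme over $\Phi_{\mathcal N}$, show that its odd arcs have infinite chromatic number. Hence Lemma 4.2 applies.

Write $\Lambda_{\mathfrak T}=\forall\bar x\,\lambda(\bar x)$. With a fresh binary symbol $G$, set
$$\Phi_1=\Phi_{\mathcal N}\wedge\forall x,y\ G(x,y),\qquad \Phi_2=\forall\bar x\,\Bigl(\bigwedge\nolimits_{i,j}G(x_i,x_j)\Rightarrow\lambda(\bar x)\Bigr).$$
The class $\mathrm{fm}(\Phi_1)$ has the SAP by Proposition 3.2. The class $\mathrm{fm}(\Phi_2)$ has the SAP as well: in the union of an amalgamation diagram, every set of pairwise $G$-related elements lies on one side.

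By the observation above,
$$\mathrm{fm}(\Phi_1)|^{\tau\cup\{G\}}\subseteq\mathrm{fm}(\Phi_2)|^{\tau\cup\{G\}}$$
holds if and only if $\mathfrak T$ tiles the quadrant. By Theorem 2.1, this is a polynomial-time reduction from non-halting to the strongly amalgamated RCP. Finally, the ADP reduces to non-halting in polynomial time, by sending $\Psi$ to a machine that searches for a diagram without an amalgam. ∎
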